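\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\icx}{\leq_{icx}}

\begin{document}

\title{Stochastic dominance and an approximation scheme for lost-sales and dual-sourcing inventory systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the lost-sales and dual-sourcing inventory problems with i.i.d.\ demand under the average cost criterion. Both are Markov decision processes whose state spaces grow exponentially with the lead time $L$. We show that a policy which revises its regular order rate only $O(\varepsilon^{-2})$ times per lead time can come within a factor $1+\varepsilon$ of optimal, for every demand distribution and all costs. The comparison holds for the whole long-run distributions of stock and backlog, in the increasing convex order. For demand on $\{0,\ldots,N\}$, a $(1+\varepsilon)$-optimal policy is then obtained from a linear program over occupation measures of size $(N+L)^{O(1/\varepsilon^{2})}$. This gives a polynomial-time approximation scheme for both problems in which the lead times, the costs, and the table of demand probabilities are all part of the input. For lost sales, the scheme also accepts stochastic dominance constraints on the stock. We close with a spare parts example.
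\end{abstract}

\section{Introduction}

Inventory systems with delivery delays are among the oldest Markov decision processes (MDPs). With one supplier and backlogged demand, the outstanding orders can be summarized by one number. This reduction fails when unmet demand is lost, or when a second and faster supplier is available. The state must then list the outstanding orders one by one. In this paper we ask whether these two problems can be solved to any prescribed relative accuracy in time polynomial in the lead time. We show that they can.

The lost-sales model goes back to \cite{KS58}. Bounds on its optimal orders are derived in \cite{Mor69}, and its discrete convexity is established in \cite{Zip08}. \cite{WS77} shows that optimal dual-sourcing policies depend on the pipeline of orders once the two lead times differ by more than one period. \cite{SJS10} observes that lost sales is a special case of dual sourcing. These structural results leave dynamic programming exponential in the lead time.

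Several approximation guarantees are known. \cite{LJN08} gives a dual-balancing policy for lost sales whose finite horizon cost is at most twice the optimum, for demands more general than ours. \cite{Xin22} obtains the factor $1.79$ for continuous review versions of both models with Poisson demand. \cite{CDJ14} gives an additive approximation scheme for lost sales when the lead time is a fixed constant.

A second line of work, surveyed in \cite{GRW21}, is asymptotic. Base-stock policies become optimal as the lost-sales penalty grows \cite{HJMR09}. Constant orders become optimal as the lead time grows \cite{GKLSS16}, at an exponential rate \cite{XG16}, and \cite{XG18} proves asymptotic optimality of constant regular orders for dual sourcing. \cite{JA24} studies one family of policies in both limits. In each of these results the other parameters are held fixed. For instance, the lead time beyond which constant orders are $(1+\varepsilon)$-optimal depends on the costs and on the demand, and dynamic programming is exponential in that threshold. The regime in which the penalty and the lead time grow together, considered in \cite{Rei04}, is covered by neither limit. To the best of our knowledge, no polynomial-time guarantee below $2$ over all instances was known for either periodic review model.

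Our dominance statements draw on an idea of Haskell and Jain \cite{HJ13}. They compare the long-run distribution generated by a policy with a benchmark in a stochastic order, and they observe that this comparison is linear in the occupation measure. They use it to model risk. We do the same in Section 5, and we state our structural result as such a comparison, with a slight enlargement of the optimal policy's own stock as the benchmark. To reduce dimension, we run the optimal policy on a clock that stops at random, and we average over the clock. Dominance survives the averaging, and the averaged orders vary so slowly that a few numbers describe the pipeline. Averaging orders by Jensen's inequality is also central to \cite{GKLSS16,XG16,XG18}, where all dependence on past demand is averaged away. The random clock preserves that dependence.

The paper has two main results. First, Theorem \ref{thm:dom} shows that any stationary policy can be replaced by one that revises its regular order rate $O(\varepsilon^{-2})$ times per lead time. Stock and backlog grow by at most a factor $1+\varepsilon$ in the increasing convex order, and the mean quantity lost or expedited grows by at most the same factor. Only a finite mean demand is required. Second, Theorem \ref{thm:ptas} computes a $(1+\varepsilon)$-optimal policy by linear programming. For fixed $\varepsilon$, the running time is polynomial in the lead time $L$, the largest demand $N$, and the bit length of the costs and probabilities. Thus $L$ is counted in unary and the demand distribution is given as a full table.

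Section 2 sets up the two models and the stochastic order. Section 3 derives a linear program for policies that order at a constant rate within blocks of periods, and Section 4 proves that such policies are nearly optimal. Section 5 treats dominance constraints and censored demand. An example follows in Section 6, and Section 7 concludes.

\section{Inventory MDPs and stochastic dominance}

We first give one model that covers both problems, and then record the properties of the stochastic order that we need.

\subsection{Average cost inventory systems}

The demands $D_{1},D_{2},\ldots$ are i.i.d.\ and nonnegative, with mean $d\in(0,\infty)$. Let $\F_{0}$ be a $\sigma$-algebra, independent of the demands, that carries the initial condition and any randomization. Put $\F_{t}=\F_{0}\vee\sigma(D_{1},\ldots,D_{t})$ for $t\geq1$ and $\F_{t}=\F_{0}$ for $t<0$. We write $x^{+}=\max\{x,0\}$ and $x^{-}=\max\{-x,0\}$.

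Let $L\geq1$ be the regular lead time and $\ell<L$ the express lead time, and set $\tau=L-\ell$. In period $t$ the system receives a regular delivery $a_{t}\geq0$ and an express delivery $e_{t}\geq0$. The net stock at the end of the period is
\begin{equation}
X_{t}=X_{t-1}+a_{t}+e_{t}-D_{t}.\label{eq:bal}
\end{equation}
A \textit{policy} $\pi$ is a choice of integrable $X_{0}$ and $(a_{t},e_{t})_{t\geq1}$ such that $X_{0}$ is $\F_{0}$-measurable, $a_{t}$ is $\F_{t-L-1}$-measurable, and $e_{t}$ is $\F_{t-\ell-1}$-measurable. Given $h,b,c>0$, let $G(x)=hx^{+}+bx^{-}$ and
\[
C(\pi)\triangleq\limsup_{T\rightarrow\infty}\frac{1}{T}\sum_{t=1}^{T}\E\left[G(X_{t})+c\,e_{t}\right],\qquad C^{*}\triangleq\inf_{\pi}C(\pi).
\]

In the \textit{dual-sourcing} problem, $0\leq\ell<L$ and $c$ is the premium paid per express unit. As usual, the regular unit price is normalized to zero. In the \textit{lost-sales} problem, $\ell=-1$ and we require $X_{t}\geq0$ for all $t\geq0$. Here $e_{t}$ is the lost demand, $c$ is the penalty, and $b$ plays no role. In both problems $C^{*}$ is finite, as the policy $a_{t}=0$, $e_{t}=D_{t-\ell-1}$ for $t>\ell+1$ shows.

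Let $A_{t}$, $E_{t}$, and $S_{t}$ be the sums of $a_{s}$, $e_{s}$, and $D_{s}$ over $1\leq s\leq t$. They vanish for $t\leq0$. A policy \textit{starts empty} if $X_{0}=A_{L}=E_{\ell}=0$. Our definition allows other initial conditions, and it allows more demand to be lost than is necessary. Neither freedom changes $C^{*}$.

\begin{lem}\label{lem:start}
For every policy $\pi$ of finite cost there is a policy $\pi'$ that starts empty, has $C(\pi')\leq C(\pi)$, and has $a'_{t}=a_{t}$ for all large $t$, almost surely. For lost sales, it satisfies $X'_{t}=(X'_{t-1}+a'_{t}-D_{t})^{+}\leq X_{t}$.
\end{lem}
\begin{proof}
Remove the initial stock and pipeline, whose total is $W=X_{0}+A_{L}+E_{\ell}$.

For lost sales, keep $a_{t}$ for $t>L$ and set $e'_{t}=(X'_{t-1}+a'_{t}-D_{t})^{-}$. Induction gives $X'_{t}\leq X_{t}$, and then (\ref{eq:bal}) gives $E'_{t}\leq E_{t}+W$.

For dual sourcing, add $W^{+}$ to $a_{L+1}$, and cancel the first $W^{-}$ units among the remaining orders, in order of placement. The total quantity ordered by $\pi$ is infinite almost surely, since otherwise $\E X_{t}^{-}\rightarrow\infty$. So the two systems eventually coincide. Since $|X'_{t}-X_{t}|\leq2(|X_{0}|+A_{L}+E_{\ell})$, dominated convergence gives $\E|X'_{t}-X_{t}|\rightarrow0$. Also $E'_{t}\leq E_{t}$.
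\end{proof}

\subsection{Stochastic dominance}

\begin{defn}
For nonnegative integrable random variables, $Z\icx Y$ means that $\E(Z-\eta)^{+}\leq\E(Y-\eta)^{+}$ for all $\eta\geq0$.
\end{defn}

This is the increasing convex order; see \cite{MS02}. It implies $\E Z\leq\E Y$, and it implies that any almost sure upper bound on $Y$ also bounds $Z$. The next lemma requires no independence.

\begin{lem}\label{lem:icx}
(a) If $Z\icx Y$ and $0\leq Z'\leq\E[Z\,|\,\mathcal{G}]$ for some $\sigma$-algebra $\mathcal{G}$, then $Z'\icx Y$.

(b) Let $(Z_{i})$ be a measurable family with $Z_{i}\icx Y$ for all $i$, and let $\nu$ be a measure on the indices with total mass $\alpha\in(0,\infty)$. Then $\int Z_{i}\,\nu(di)\icx\alpha Y$.
\end{lem}
\begin{proof}
Part (a) is the conditional Jensen inequality. For (b), take expectations in
\[
\left(\int Z_{i}\,\nu(di)-\eta\right)^{+}\leq\frac{1}{\alpha}\int(\alpha Z_{i}-\eta)^{+}\,\nu(di).\qedhere
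\]
\end{proof}

\section{A linear programming formulation}

We first pass to stationary policies and bound the net stock. We then write a finite linear program for policies whose regular orders are constant within blocks.

\begin{defn}
Extend the demands to an i.i.d.\ sequence indexed by $\mathbb{Z}$. A \textit{plan} is an integrable solution $(a_{t},e_{t},X_{t})_{t\in\mathbb{Z}}$ of (\ref{eq:bal}), with the sign constraints of Section 2, of the form
\[
a_{t}=\phi_{1}(D_{t-L-1},D_{t-L-2},\ldots),\quad e_{t}=\phi_{2}(D_{t-\ell-1},D_{t-\ell-2},\ldots),\quad X_{t}=\phi_{3}(D_{t},D_{t-1},\ldots)
\]
for fixed measurable functions $\phi_{1},\phi_{2},\phi_{3}$.
\end{defn}

A plan is a policy, with $(D_{s})_{s\leq0}$ regarded as part of $\F_{0}$. When working with plans we write $\mathcal{D}_{t}=\sigma(D_{s}:s\leq t)$.

\begin{lem}\label{lem:plan}
For every policy of finite cost there is a plan $(a',e',X')$ such that
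\[
\E[f(X'_{0})+\gamma e'_{0}]\leq\limsup_{T\rightarrow\infty}\frac{1}{T}\sum_{t=1}^{T}\E[f(X_{t})+\gamma e_{t}]
\]
for all convex $f:\mathbb{R}\rightarrow[0,\infty)$ and all $\gamma\geq0$. Moreover, some plan has cost $C^{*}$.
\end{lem}
\begin{proof}
Let $s$ be uniform on $\{1,\ldots,T\}$, and consider the law of $(D_{s+t},a_{s+t},e_{s+t},X_{s+t})_{t\in\mathbb{Z}}$, with undefined entries set to zero. The cost is finite and $a_{t}\leq|X_{t}|+|X_{t-1}|+D_{t}$, so each coordinate has bounded absolute mean as $T\rightarrow\infty$. These laws are therefore tight. A weak limit point is stationary and satisfies (\ref{eq:bal}) and the sign constraints. It satisfies the stated inequalities by Fatou's lemma.

In the limit the demands are i.i.d., and $(D_{u})_{u>t}$ is independent of
\[
(D_{u},X_{u},a_{u+L+1},e_{u+\ell+1})_{u\leq t},
\]
because weak limits preserve the product form of finite-dimensional distributions. Now replace $a_{t}$, $e_{t}$, and $X_{t}$ by their conditional expectations given all the demands. By this independence and by stationarity, the result is a plan. Jensen's inequality preserves the bounds.

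For the last claim, apply the same argument to the laws of a sequence of plans whose costs tend to $C^{*}$.
\end{proof}

The next assumption is in force for the rest of this section.

\begin{assumption}\label{ass:fin}
The demand takes values in $\{0,1,\ldots,N\}$. Its probabilities and the costs $h,b,c$ are rational. We write $B\triangleq(L+1)N$.
\end{assumption}

\begin{lem}\label{lem:bound}
For every policy of finite cost that starts empty, there is a policy of no greater cost with $-B\leq X'_{t}\leq3B$ for all $t$. For lost sales, it also satisfies $X'_{t}\leq X_{t}$.
\end{lem}
\begin{proof}
We first enforce the lower bound, which is needed only for dual sourcing. Let $P_{t}=A_{t+\tau}+E_{t}-S_{t-\ell-1}$. This variable is $\F_{t-\ell-1}$-measurable, it vanishes for $t\leq\ell$, and $P_{t}\geq X_{t}$. Define
\[
E'_{t}=\max_{s\leq t}\,(E_{s}+P_{s}^{-}),\qquad A'_{t+\tau}=\max\{A_{t+\tau}+E_{t},\,S_{t-\ell-1}\}-E'_{t}.
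\]
Then $A'_{t+\tau}=A_{t+\tau}+E_{t}+P_{t}^{-}-E'_{t}\leq A_{t+\tau}$. If $E'_{t}=E'_{t-1}$, then $A'_{t+\tau}\geq A'_{t+\tau-1}$ by the definition of $A'$. Otherwise $A'_{t+\tau}=A_{t+\tau}\geq A'_{t+\tau-1}$. So $(A',E')$ defines a policy that starts empty, and
\[
X'_{t}\geq A'_{t}+E'_{t-\tau}-S_{t}\geq S_{t-L-1}-S_{t}\geq-B.
\]
With $W_{t}=E'_{t}-E_{t}\geq P_{t}^{-}$, we have
\begin{equation}
X'_{t}-X_{t}=W_{t}-W_{t-\tau}+P_{t-\tau}^{-}.\label{eq:diff}
\end{equation}

Suppose $X'_{t}>X_{t}$, so that $W_{t}>0$. We claim that some $u\in[t-\tau,t]$ has $P_{u}<0$ and $E'_{u}=E'_{t}$. If $E'_{t}>E'_{t-\tau}$, take a maximizer $u$ in the definition of $E'_{t}$; it satisfies $P_{u}^{-}\geq W_{t}$. Otherwise $W_{t}\leq W_{t-\tau}$, and (\ref{eq:diff}) shows that $u=t-\tau$ works. It follows that $X'_{t}\leq A'_{u+\tau}+E'_{u}-S_{u-\ell-1}=0$.

Hence $G(X'_{t})-G(X_{t})\leq-b(X'_{t}-X_{t})$ when $X'_{t}>X_{t}$. The same inequality holds when $X'_{t}\leq X_{t}$, because the slope of $G$ is at least $-b$. The partial sums of (\ref{eq:diff}) are nonnegative, so the cumulative holding and backlog cost does not increase.

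The extra express quantity is $W_{T}\leq\max_{s\leq T}P_{s}^{-}$. Since $P^{-}$ starts at zero and rises by at most $N$ per period,
\[
W_{T}^{2}\leq2N\sum_{s=1}^{T}P_{s}^{-}\leq2N\sum_{s=1}^{T}X_{s}^{-}.
\]
Thus $\E W_{T}=O(\sqrt{T})$, and the average cost does not increase.

We now enforce the upper bound. Rename the policy so that $X_{t}\geq-B$, and define recursively from zero
\begin{align*}
A'_{t} & =\max\left\{A'_{t-1},\,\min\{A_{t},\,S_{t-L-1}+B-E'_{t-L-1}\}\right\},\\
E'_{t} & =\max\left\{E'_{t-1},\,\min\{E_{t},\,S_{t-L-1}+B-A'_{t}\}\right\}.
\end{align*}
These sequences have the required measurability, and $A'\leq A$ and $E'\leq E$. If either inequality is strict at $t$, then $A'_{t}+E'_{t}\geq S_{t-L-1}+B\geq S_{t}$. So $\min\{X_{t},0\}\leq X'_{t}\leq X_{t}$, and the cost does not increase.

If neither sequence increases at $t$, then $X'_{t}\leq X'_{t-1}$. If $E'$ increases at $t$, then $X'_{t}\leq B$. If $A'$ increases at $t$, then
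\[
A'_{t}-A'_{t-L-1}\leq B-X'_{t-L-1}\leq2B,
\]
where $X'_{s}=0$ for $s\leq0$. In this case $X'_{t}\leq B$ if $E'_{t}=E'_{t-L-1}$. Otherwise $X'_{t}\leq X'_{u}+2B\leq3B$, where $u$ is the last time up to $t$ at which $E'$ increases. Induction completes the proof.
\end{proof}

Fix an integer $m$ with $1\leq m\leq L$, and divide time into blocks $\mathcal{B}_{k}=\{km+1,\ldots,km+m\}$. An \textit{$m$-block policy} is a policy for which $a_{t}$ is constant on each block. Its deliveries may be fractional. To return to integers, let $\Sigma$ be the set of \textit{patterns}
\[
\bigl(\lfloor x+j\rho\rfloor-\lfloor x+(j-1)\rho\rfloor\bigr)_{j=1}^{m},\qquad x\in[0,1),\ \rho\in[0,9B].
\]
These are segments of the regular sequences of \cite{Haj85}. Let $\rho'$ be the fractional part of $\rho$. The $O(m^{2})$ lines $x+j\rho'=n$, with $j\leq m$ and $n$ an integer, cut the unit square into $O(m^{4})$ faces. A pattern is determined by $\lfloor\rho\rfloor$ and the face containing $(x,\rho')$. So $|\Sigma|=O(Bm^{4})$, and $\Sigma$ can be listed in polynomial time.

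The next lemma uses the common threshold rounding familiar from discrete convex analysis \cite{Mur03}.

\begin{lem}\label{lem:round}
Consider an $m$-block policy with $-2B\leq X_{t}\leq6B$ for all $t\geq0$. There is an integer-valued policy $(\hat{a},\hat{e},\hat{X})$ with the same bounds, whose regular deliveries on each block $\mathcal{B}_{k}$ form an $\F_{km-L}$-measurable pattern in $\Sigma$. It satisfies $\E\hat{e}_{t}=\E e_{t}$, and $\E f(\hat{X}_{t})=\E f(X_{t})$ for every $f$ that is affine between consecutive integers.
\end{lem}
\begin{proof}
Add to $\F_{0}$ an independent variable $U$, uniform on $[0,1)$. Let $\hat{a}_{t}$ and $\hat{e}_{t}$ be the increments of $\lfloor X_{0}+A_{t}+U\rfloor$ and of $-\lfloor U-E_{t}\rfloor$, and let
\[
\hat{X}_{t}=\lfloor X_{0}+A_{t}+U\rfloor-\lfloor U-E_{t}\rfloor-S_{t}.
\]
The arguments of the two floors differ by $X_{t}+S_{t}$, so $\hat{X}_{t}\in\{\lfloor X_{t}\rfloor,\lceil X_{t}\rceil\}$. Averaging over $U$ returns $X_{t}$ and $e_{t}$, which proves the two identities. By (\ref{eq:bal}), $a_{t}\leq8B+N\leq9B$. The deliveries on $\mathcal{B}_{k}$ form the pattern with $\rho=a_{km+1}$ and with $x$ equal to the fractional part of $X_{0}+A_{km}+U$.
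\end{proof}

We now define a finite MDP. The express pipeline is removed in the standard way, through the position
\[
I_{t}\triangleq X_{t}+\sum_{s=t-\ell}^{t}D_{s},\qquad\text{which satisfies}\qquad I_{t}=I_{t-1}-D_{t-\ell-1}+a_{t}+e_{t}.
\]
The position $I_{t}$ is $\F_{t-\ell-1}$-measurable. So $\E G(X_{t})=\E g(I_{t})$ for $t>\ell$, where $g(y)\triangleq\E G(y-S_{\ell+1})$. For lost sales, $I_{t}=X_{t}$ and $g=G$. Let $\mathcal{Y}$ be the set of integers in $[-2B,7B]$ for dual sourcing, and in $[0,7B]$ for lost sales.

A \textit{state} is a pair $s=(v,z)$. The integer $v\in[\min\mathcal{Y}-N,\max\mathcal{Y}]$ represents $I_{t-1}-D_{t-\ell-1}$. The vector $z$ lists the regular deliveries already committed for periods $t,t+1,\ldots$. It is a suffix of a concatenation of patterns, and its length is between $\tau$ and $\tau+m-1$.

An \textit{action} $u$ chooses $y\in\mathcal{Y}$ with $y\geq v+z_{1}$. If $z$ has length $\tau$, the action also appends a pattern to $z$. The cost is
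\[
r(s,u)=g(y)+c\,(y-v-z_{1}).
\]
The next state is obtained by deleting the first entry of $z$ and replacing $v$ by $y-D$, for a fresh demand $D$. Let $K$ be the set of feasible state-action pairs and $Q$ the transition law. Our linear program, over occupation measures $\mu$ on $K$, is
\begin{align}
\min\hspace{0.2in} & \langle\mu,r\rangle\label{LP}\\
\mbox{s.t.}\hspace{0.2in} & \sum_{u:(s,u)\in K}\mu(s,u)=\sum_{(s',u')\in K}Q(s\,|\,s',u')\,\mu(s',u'),\qquad\text{for all states }s,\label{LP1}\\
 & \langle\mu,1\rangle=1,\quad\mu\geq0.\label{LP2}
\end{align}
At a state with no feasible action, (\ref{LP1}) forbids any inflow. There are at most $m|\Sigma|^{\lceil\tau/m\rceil+1}$ vectors $z$. The program therefore has $(N+L)^{O(L/m)}$ variables and constraints.

\begin{thm}\label{thm:lp}
(a) Every feasible $\mu$ defines a policy of cost $\langle\mu,r\rangle$. For lost sales, each $X_{t}$ has the law of $y$ under $\mu$.

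(b) For every $m$-block policy $\pi$ with $-2B\leq X_{t}\leq6B$, there is a feasible $\mu$ with $\langle\mu,r\rangle\leq C(\pi)$. For lost sales, it also satisfies
\[
\langle\mu,(y-\eta)^{+}\rangle\leq\limsup_{T\rightarrow\infty}\frac{1}{T}\sum_{t=1}^{T}\E(X_{t}-\eta)^{+}\qquad\text{for all integers }\eta.
\]
\end{thm}
\begin{proof}
(a) Draw the pair at stage $0$ from $\mu$. Move from stage $t$ to stage $t+1$ with the demand $D_{t-\ell}$, which is simulated if $t-\ell\leq0$. Draw each new action from the conditional law of $\mu$ given the state. By (\ref{LP1}), every pair has law $\mu$. At stage $t$ put
\[
a_{t}=z_{1},\qquad e_{t}=y-v-z_{1},\qquad X_{t}=y-\sum_{s=t-\ell}^{t}D_{s}.
\]
Then (\ref{eq:bal}) holds. The pair at stage $t$ is $\F_{t-\ell-1}$-measurable, and it determines $a_{t},\ldots,a_{t+\tau}$. So we have a policy, and its expected cost in every period is $\langle\mu,r\rangle$.

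(b) Apply Lemma \ref{lem:round}, and append the pattern of $\mathcal{B}_{k}$ at stage $km+1-\tau$. For all large $t$ we obtain a pair in $K$, with $y=\hat{I}_{t}$, that is $\F_{t-\ell-1}$-measurable. It is independent of $D_{t-\ell}$, so the next state has conditional law $Q$. Any limit point $\mu$ of the time averages of the laws of these pairs is therefore feasible. The inequalities follow because $G$ and $(x-\eta)^{+}$ are affine between consecutive integers.
\end{proof}

\section{Establishing near-optimality}

The linear program has polynomial size when $m$ is a fixed fraction of $L$. We now show that blocks of this length lose very little. Assumption \ref{ass:fin} is not needed until Theorem \ref{thm:ptas}.

Fix $\varepsilon\in(0,1]$ and set
\begin{equation}
q=\lceil6/\varepsilon\rceil,\qquad m=\max\left\{1,\left\lfloor L/(2q^{2})\right\rfloor\right\}.\label{eq:m}
\end{equation}
Then $L/m\leq4q^{2}\leq196/\varepsilon^{2}$. If $L<2q^{2}$, then $m=1$ and every policy is an $m$-block policy. So we assume $L\geq2q^{2}$ in the construction, and we put
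\[
M=qm,\qquad R=\lfloor L/2\rfloor,\qquad\text{so that}\quad M\leq R/q.
\]

Fix a plan $(a,e,X)$ and let $\lambda=\E e_{0}$. Its stock, backlog, and express rate are the benchmarks against which we measure errors.

\begin{defn}
A random variable $Z\geq0$ is \textit{$(\alpha,\beta)$-small} if $Z\leq Z^{1}+Z^{2}+Z^{3}$ for some nonnegative random variables with
\[
Z^{1}\icx\alpha X_{0}^{+},\qquad Z^{2}\icx\alpha X_{0}^{-},\qquad\E Z^{3}\leq\beta\lambda.
\]
\end{defn}

The three parts can always be taken to be functions of $Z$ that sum to $Z$. Indeed, by Lemma \ref{lem:icx}(a) we may replace each $Z^{i}$ by $\E[Z^{i}\,|\,Z]$ and then scale the parts down proportionally. In particular, smallness depends only on the law of $Z$. By Lemma \ref{lem:icx}(b), a mixture of $(\alpha,\beta)$-small variables with total weight at most $\kappa$ is $(\kappa\alpha,\kappa\beta)$-small.

Regular deliveries cannot respond to recent demand. This limits how much they can fluctuate.

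\begin{lem}\label{lem:window}
Let $\Gamma_{t}=\sum_{i=0}^{M-1}(a_{t-i}-d)$. Then $|\Gamma_{t}|$ is $(2,M)$-small.
\end{lem}
\begin{proof}
Since $M\leq L$, the variable $\Gamma_{t}$ is $\mathcal{D}_{t-M}$-measurable. Sum (\ref{eq:bal}) over the $M$ periods ending at $t$ and condition on $\mathcal{D}_{t-M}$ to get
\[
\Gamma_{t}=\E\Bigl[X_{t}-X_{t-M}-\sum_{i=0}^{M-1}e_{t-i}\,\Big|\,\mathcal{D}_{t-M}\Bigr].
\]
As the three parts, take the conditional expectations of $X_{t}^{+}+X_{t-M}^{+}$, of $X_{t}^{-}+X_{t-M}^{-}$, and of $\sum_{i}e_{t-i}$.
\end{proof}

Next we build the random clock, independently of the demands. Divide $\mathbb{Z}$ into \textit{cycles} of $R$ consecutive periods, with a uniformly random offset. In each cycle the first $2m+J_{1}+J_{2}$ periods are \textit{paused} and the others are \textit{active}. Here $J_{1}$ and $J_{2}$ are independent and uniform on $\{0,\ldots,M-1\}$, and they are drawn afresh for each cycle. Since $2m+2M<R$, every cycle has periods of both kinds.

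Let $\xi_{t}$ be the indicator that period $t$ is active. For every $t$,
\[
\theta\triangleq\E\xi_{t}=1-\frac{2m+M-1}{R}\geq1-\frac{4}{3q},\qquad\mathbb{P}(\xi_{t}\neq\xi_{t+1})=\frac{2}{R}.
\]
Since $q\geq6$, it follows that
\begin{equation}
\theta^{-1}\leq\min\{9/7,\ 1+2/q\}.\label{eq:theta}
\end{equation}

Number the active periods consecutively, through a function $n(t)$ with $n(t)-n(t-1)=\xi_{t}$. Put $\tilde{D}_{n(t)}=D_{t}$ for each active $t$. For every realization of the clock, $\tilde{D}$ is an i.i.d.\ demand sequence. Let $(\tilde{a},\tilde{e},\tilde{X})$ be the plan evaluated on $\tilde{D}$. Write $\E_{\xi}$ for the average over the clock with the demands held fixed, and define
\[
\bar{a}_{t}=\theta^{-1}\E_{\xi}\bigl[\xi_{t}\tilde{a}_{n(t)}\bigr],\qquad\bar{e}_{t}=\theta^{-1}\E_{\xi}\bigl[\xi_{t}\tilde{e}_{n(t)}\bigr],\qquad\bar{X}_{t}=\theta^{-1}\E_{\xi}\bigl[\tilde{X}_{n(t)}\bigr].
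\]
The functions $\phi_{i}$ do not depend on time, so the origin of the numbering does not matter.

\begin{lem}\label{lem:avg}
The triple $(\bar{a},\bar{e},\bar{X})$ is a plan, with $\bar{X}_{t}^{\pm}\icx\theta^{-1}X_{0}^{\pm}$ and $\E\bar{e}_{t}=\lambda$. Moreover, $\bar{a}_{t}$ is $\mathcal{D}_{t-L-1-2m}$-measurable.
\end{lem}
\begin{proof}
In active and paused periods alike,
\[
\tilde{X}_{n(t)}-\tilde{X}_{n(t-1)}=\xi_{t}\bigl(\tilde{a}_{n(t)}+\tilde{e}_{n(t)}-D_{t}\bigr).
\]
Apply $\theta^{-1}\E_{\xi}$ to obtain (\ref{eq:bal}). The clock is stationary, so the averaged quantities are time-invariant functions of the demands. Given the clock, $\tilde{X}_{n(t)}$ and $\tilde{e}_{n(t)}$ have the laws of $X_{0}$ and $e_{0}$. This gives $\E\bar{e}_{t}=\lambda$. It also gives the dominance, by Lemma \ref{lem:icx}(b) and the inequality $\bar{X}_{t}^{\pm}\leq\theta^{-1}\E_{\xi}[\tilde{X}_{n(t)}^{\pm}]$.

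Pauses can only lengthen delays, so $\bar{X}_{t}$ is $\mathcal{D}_{t}$-measurable and $\bar{e}_{t}$ is $\mathcal{D}_{t-\ell-1}$-measurable. If $D_{s}$ is an argument of $\tilde{a}_{n(t)}$, then $(s,t]$ contains at least $L+1$ active periods. It then contains a complete cycle, and hence at least $2m$ paused periods. Thus $t-s\geq L+1+2m$.
\end{proof}

The fixed part of each pause has provided $2m$ periods of advance notice. The random part makes the deliveries smooth.

\begin{lem}\label{lem:smooth}
For every $t$, the variable $|\bar{a}_{t+1}-\bar{a}_{t}|$ is $(6/M^{2},\,3/M)$-small.
\end{lem}
\begin{proof}
Since $\E\xi_{t}=\E\xi_{t+1}$,
\begin{equation}
\theta(\bar{a}_{t+1}-\bar{a}_{t})=\E_{\xi}\bigl[\xi_{t+1}(\tilde{a}_{n(t+1)}-d)-\xi_{t}(\tilde{a}_{n(t)}-d)\bigr].\label{eq:inc}
\end{equation}
The interval $[t-L+1,t-1]$ has at least $2R-1$ periods, so it contains a complete cycle. Fix the whole clock except for the variables $J_{1},J_{2}$ of the first such cycle. This fixes $\xi_{t}$ and $\xi_{t+1}$.

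Choose the numbering with $n(t-L)=0$. Then $n(t)=n^{*}-J_{1}-J_{2}$ for a fixed integer $n^{*}\leq L$. For $n\leq L+1$, the delivery $\tilde{a}_{n}$ is a function of $(\tilde{D}_{k})_{k\leq0}$. These are the demands of the active periods up to $t-L$, so $\tilde{a}_{n}$ does not depend on $J_{1}$ or $J_{2}$. For such $n$, let
\[
\tilde{\Gamma}_{n}=\sum_{i=0}^{M-1}(\tilde{a}_{n-i}-d),\qquad F(n)=\frac{1}{M^{2}}\sum_{i=0}^{M-1}\tilde{\Gamma}_{n-i}.
\]
As a function of the demands, each $\tilde{\Gamma}_{n}$ has the law of $\Gamma_{0}$.

The average over $J_{1},J_{2}$ of the bracket in (\ref{eq:inc}) is $\xi_{t+1}F(n^{*}+1)-\xi_{t}F(n^{*})$. If both periods are paused, this is zero. If both are active, it telescopes to
\[
M^{-2}\bigl(\tilde{\Gamma}_{n^{*}+1}-\tilde{\Gamma}_{n^{*}+1-M}\bigr).
\]
If exactly one is active, it is, up to sign, a combination of the $\tilde{\Gamma}_{n}$ with total weight $1/M$. This last case has probability $2/R$.

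Now average over the rest of the clock. We find that $|\bar{a}_{t+1}-\bar{a}_{t}|$ is at most a mixture of variables distributed as $|\Gamma_{0}|$. By (\ref{eq:theta}) and $M/R\leq1/6$, the total weight is at most
\[
\frac{1}{\theta}\left(\frac{2}{M^{2}}+\frac{2}{RM}\right)\leq\frac{9}{7}\cdot\frac{7}{6}\cdot\frac{2}{M^{2}}=\frac{3}{M^{2}}.
\]
Lemma \ref{lem:window} completes the proof.
\end{proof}

It remains to flatten the deliveries within each block. The excess has three parts. We deliver the first early, the second late, and the third by express.

\begin{thm}\label{thm:dom}
Let $\varepsilon\in(0,1]$, and let $m$ be given by (\ref{eq:m}). For every plan $(a,e,X)$ there is an $m$-block policy $(a',e',X')$ such that, for all $t,k\geq0$,
\[
(X'_{t})^{+}\icx(1+\varepsilon)X_{0}^{+},\qquad(X'_{t})^{-}\icx(1+\varepsilon)X_{0}^{-},\qquad\frac{1}{m}\sum_{s\in\mathcal{B}_{k}}\E e'_{s}\leq(1+\varepsilon)\,\E e_{0}.
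\]
\end{thm}
\begin{proof}
If $L<2q^{2}$, take the plan itself. Otherwise, for $k\in\mathbb{Z}$ define
\[
\rho_{k}=\min_{t\in\mathcal{B}_{k}}\bar{a}_{t},\qquad\delta_{k}=\sum_{t\in\mathcal{B}_{k}}(\bar{a}_{t}-\rho_{k})\leq m\sum_{t=km+1}^{km+m-1}|\bar{a}_{t+1}-\bar{a}_{t}|.
\]
By Lemma \ref{lem:smooth} and $M=qm$, the excess $\delta_{k}$ is $(6/q^{2},\,3m/q)$-small. Write $\delta_{k}=\delta_{k}^{1}+\delta_{k}^{2}+\delta_{k}^{3}$, where the three parts are functions of $\delta_{k}$. For $t\in\mathcal{B}_{k}$, split $\bar{a}_{t}-\rho_{k}=w_{t}^{1}+w_{t}^{2}+w_{t}^{3}$ in the same proportions. By Lemma \ref{lem:avg}, all of these variables are $\mathcal{D}_{(k-1)m-L-1}$-measurable.

For $t=km+j$ with $1\leq j\leq m$, put
\[
a'_{t}=\rho_{k}+\frac{\delta_{k+1}^{1}+\delta_{k-1}^{2}}{m},\qquad e'_{t}=\bar{e}_{t}+w_{t}^{3},\qquad X'_{t}=\bar{X}_{t}+H_{t}-V_{t},
\]
where
\[
H_{t}=\frac{j}{m}\,\delta_{k+1}^{1}+\sum_{s\in\mathcal{B}_{k},\,s>t}w_{s}^{1},\qquad V_{t}=\Bigl(1-\frac{j}{m}\Bigr)\delta_{k-1}^{2}+\sum_{s\in\mathcal{B}_{k},\,s\leq t}w_{s}^{2}.
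\]
For every $j$, including $j=1$, we have
\[
H_{t}-H_{t-1}=\delta_{k+1}^{1}/m-w_{t}^{1},\qquad V_{t}-V_{t-1}=w_{t}^{2}-\delta_{k-1}^{2}/m.
\]
So (\ref{eq:bal}) holds. On $\mathcal{B}_{k}$ the delivery $a'_{t}$ is constant and $\mathcal{D}_{km-L-1}$-measurable. Also $e'_{t}$ is $\mathcal{D}_{t-\ell-1}$-measurable and $X'_{0}$ is $\mathcal{D}_{0}$-measurable.

Finally,
\[
(X'_{t})^{+}\leq\bar{X}_{t}^{+}+\delta_{k}^{1}+\delta_{k+1}^{1},\qquad(X'_{t})^{-}\leq\bar{X}_{t}^{-}+\delta_{k-1}^{2}+\delta_{k}^{2}.
\]
Lemmas \ref{lem:icx} and \ref{lem:avg} give both dominance relations, with the factor
\[
\theta^{-1}+12/q^{2}\leq1+4/q\leq1+\varepsilon.
\]
For lost sales $X_{0}^{-}=0$, so $X'_{t}\geq0$ as required. The mean express rate on a block is $\lambda+\E\delta_{k}^{3}/m\leq(1+3/q)\lambda$.
\end{proof}

The construction does not involve $h$, $b$, or $c$. Applying it to an optimal plan gives the following bound.

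\begin{cor}\label{cor:block}
For lost sales and for dual sourcing, with any lead times, any costs, and any demand of finite mean, some $m$-block policy with $m\geq\varepsilon^{2}L/196$ has cost at most $(1+\varepsilon)C^{*}$.
\end{cor}
\begin{proof}
Combine Lemma \ref{lem:plan} with Theorem \ref{thm:dom}, and recall that $\icx$ orders the means.
\end{proof}

We can now prove the approximation scheme.

\begin{thm}\label{thm:ptas}
Suppose Assumption \ref{ass:fin} holds, and let $\varepsilon\in(0,1]$. For lost sales and for dual sourcing, an integer-valued policy that starts empty and has cost at most $(1+\varepsilon)C^{*}$ can be computed in time $(N+L)^{O(1/\varepsilon^{2})}$ times a polynomial in the bit length of the costs and probabilities.
\end{thm}
\begin{proof}
Start from an optimal plan, and apply Lemmas \ref{lem:start}, \ref{lem:bound}, and \ref{lem:plan} in turn. The result is an optimal plan. Taking $f$ in Lemma \ref{lem:plan} to be the distance to $[-B,3B]$ shows that its net stock lies in this interval.

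Theorem \ref{thm:dom} turns this plan into an $m$-block policy of cost at most $(1+\varepsilon)C^{*}$. The two dominance relations force $-2B\leq X'_{t}\leq6B$. By Theorem \ref{thm:lp}(b), problem (\ref{LP})--(\ref{LP2}) is feasible and has value at most $(1+\varepsilon)C^{*}$.

The algorithm solves this linear program. Since $L/m\leq196/\varepsilon^{2}$, it has $(N+L)^{O(1/\varepsilon^{2})}$ variables and constraints. Its coefficients have polynomial bit length, and $g$ is computed by repeated convolution. Linear programs are solvable in polynomial time \cite{Kha79}. Theorem \ref{thm:lp}(a) and Lemma \ref{lem:start} convert an optimal solution into the required policy.
\end{proof}

The random clock appears only in the analysis. The computed policy looks up its actions in the table $\mu$. The value of the linear program, divided by $1+\varepsilon$, is also a lower bound on the cost of every policy.

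\section{Variations and extensions}

\subsection{Dominance constraints on the stock}

Theorem \ref{thm:dom} controls whole distributions, so it is compatible with the risk constraints of \cite{HJ13}. Consider lost sales under Assumption \ref{ass:fin}. Let $Y\geq0$ be a benchmark with finitely many values, and with rational values and probabilities. The dominance-constrained problem is
\begin{align}
\inf\hspace{0.2in} & C(\pi)\label{DOM}\\
\mbox{s.t.}\hspace{0.2in} & \limsup_{T\rightarrow\infty}\frac{1}{T}\sum_{t=1}^{T}\E(X_{t}-\eta)^{+}\leq\E(Y-\eta)^{+},\qquad\forall\eta\geq0.\label{DOM1}
\end{align}
It is feasible, because one may hold no stock at all. Let $C_{Y}^{*}$ be its value. We add to problem (\ref{LP})--(\ref{LP2}) the linear constraints
\begin{equation}
\langle\mu,(y-\eta)^{+}\rangle\leq\E\bigl((1+\varepsilon)Y-\eta\bigr)^{+},\qquad\eta=0,1,\ldots,7B.\label{LP3}
\end{equation}

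\begin{thm}\label{thm:risk}
Within the time bound of Theorem \ref{thm:ptas}, with $Y$ included in the input, one can compute a policy that starts empty, has cost at most $(1+\varepsilon)C_{Y}^{*}$, and satisfies
\[
\E(X_{t}-\eta)^{+}\leq\E\bigl((1+\varepsilon)Y-\eta\bigr)^{+}
\]
for all $t$ and all integers $\eta\geq0$.
\end{thm}
\begin{proof}
For lost sales, Lemmas \ref{lem:start} and \ref{lem:bound} only decrease the stock, so they preserve (\ref{DOM1}). Lemma \ref{lem:plan} then turns any feasible policy of finite cost into a plan of no greater cost with $X_{0}\leq3B$ and $X_{0}\icx Y$. These properties survive the limit at the end of its proof, so such a plan attains $C_{Y}^{*}$.

By Theorems \ref{thm:dom} and \ref{thm:lp}(b), the linear program with (\ref{LP3}) added is feasible and has value at most $(1+\varepsilon)C_{Y}^{*}$. Solve it, and apply Theorem \ref{thm:lp}(a) and Lemma \ref{lem:start}. The resulting stock never exceeds $7B$, which covers $\eta>7B$.
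\end{proof}

As in \cite{HJ13}, the multipliers $\Lambda_{\eta}\geq0$ of (\ref{LP3}) combine into one increasing convex function $\sum_{\eta}\Lambda_{\eta}(x-\eta)^{+}$. In the dual program it is added to the holding cost.

\subsection{Censored demand}

Our policies use past demands, while a lost-sales system may record only its sales. When the shelf empties, the controller can draw a substitute demand from the known distribution, conditioned on being at least the stock that was available. The substitute demands are again i.i.d.\ with the same law, and they produce the same sales and stock. All of our lost-sales guarantees therefore hold with censored observations.

\section{Spare parts}

Consider a depot that receives at most one request for a part in each period, so that $N=1$. Replenishment takes $L$ periods. A request that finds the shelf empty is filled elsewhere at cost $c$. Even when at most one part is ordered per period, there are $2^{L}$ possible pipelines. If $c/h$ grows in proportion to $L$, then neither the large penalty limit nor the long lead time limit applies. Theorem \ref{thm:ptas} finds a $(1+\varepsilon)$-optimal policy from a linear program of size $(L+1)^{O(1/\varepsilon^{2})}$, whatever the request probability and the ratio $c/h$.

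Suppose also that the depot has room to carry only $\kappa$ parts from one period to the next. We take the constant benchmark $Y=\kappa$ in Theorem \ref{thm:risk}. The constraint at $\eta=\lceil(1+\varepsilon)\kappa\rceil$ has right-hand side zero, so the computed policy never carries more than $\lceil(1+\varepsilon)\kappa\rceil$ parts. Its cost is at most $1+\varepsilon$ times that of the best policy that never carries more than $\kappa$.

\section{Conclusion}

Lost-sales and dual-sourcing systems with i.i.d.\ demand can be controlled to within a factor $1+\varepsilon$ by revising the regular order rate $O(\varepsilon^{-2})$ times per lead time. This bound does not depend on the costs or on the demand distribution. It follows from a stochastic dominance comparison between long-run distributions, and it reduces both problems to linear programs of polynomial size.

Three questions remain. First, our running time is exponential in $1/\varepsilon^{2}$, and we do not know whether a fully polynomial scheme exists. Second, the algorithm is polynomial in $N$ and $L$ rather than in their logarithms. Corollary \ref{cor:block} needs no bound on the demand, so it may be a starting point for more compact encodings. Third, the random clock relies on the demands being i.i.d., and nonstationary demand will need a different argument.

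\begin{thebibliography}{99}

\bibitem{CDJ14} W. Chen, M. Dawande, and G. Janakiraman. Fixed-dimensional stochastic dynamic programs: An approximation scheme and an inventory application. \emph{Operations Research}, 62, 2014.

\bibitem{GKLSS16} D. A. Goldberg, D. A. Katz-Rogozhnikov, Y. Lu, M. Sharma, and M. S. Squillante. Asymptotic optimality of constant-order policies for lost sales inventory models with large lead times. \emph{Mathematics of Operations Research}, 41, 2016.

\bibitem{GRW21} D. A. Goldberg, M. I. Reiman, and Q. Wang. A survey of recent progress in the asymptotic analysis of inventory systems. \emph{Production and Operations Management}, 30, 2021.

\bibitem{Haj85} B. Hajek. Extremal splittings of point processes. \emph{Mathematics of Operations Research}, 10, 1985.

\bibitem{HJ13} W. B. Haskell and R. Jain. Stochastic dominance-constrained Markov decision processes. \emph{SIAM Journal on Control and Optimization}, 51, 2013.

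\bibitem{HJMR09} W. T. Huh, G. Janakiraman, J. A. Muckstadt, and P. Rusmevichientong. Asymptotic optimality of order-up-to policies in lost sales inventory systems. \emph{Management Science}, 55, 2009.

\bibitem{KS58} S. Karlin and H. Scarf. Inventory models of the Arrow--Harris--Marschak type with time lag. In \emph{Studies in the Mathematical Theory of Inventory and Production}. Stanford University Press, 1958.

\bibitem{Kha79} L. G. Khachiyan. A polynomial algorithm in linear programming. \emph{Soviet Mathematics Doklady}, 20, 1979.

\bibitem{LJN08} R. Levi, G. Janakiraman, and M. Nagarajan. A 2-approximation algorithm for stochastic inventory control models with lost sales. \emph{Mathematics of Operations Research}, 33, 2008.

\bibitem{Mor69} T. E. Morton. Bounds on the solution of the lagged optimal inventory equation with no demand backlogging and proportional costs. \emph{SIAM Review}, 11, 1969.

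\bibitem{MS02} A. M\"uller and D. Stoyan. \emph{Comparison Methods for Stochastic Models and Risks}. Wiley, 2002.

\bibitem{Mur03} K. Murota. \emph{Discrete Convex Analysis}. SIAM, 2003.

\bibitem{Rei04} M. I. Reiman. A new and simple policy for the continuous review lost sales inventory model. Unpublished manuscript, 2004.

\bibitem{SJS10} A. Sheopuri, G. Janakiraman, and S. Seshadri. New policies for the stochastic inventory control problem with two supply sources. \emph{Operations Research}, 58, 2010.

\bibitem{JA24} W. van Jaarsveld and J. Arts. Projected inventory-level policies for lost sales inventory systems: Asymptotic optimality in two regimes. \emph{Operations Research}, 72, 2024.

\bibitem{WS77} A. S. Whittemore and S. C. Saunders. Optimal inventory under stochastic demand with two supply options. \emph{SIAM Journal on Applied Mathematics}, 32, 1977.

\bibitem{Xin22} L. Xin. 1.79-approximation algorithms for continuous review single-sourcing lost-sales and dual-sourcing inventory models. \emph{Operations Research}, 70, 2022.

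\bibitem{XG16} L. Xin and D. A. Goldberg. Optimality gap of constant-order policies decays exponentially in the lead time for lost sales models. \emph{Operations Research}, 64, 2016.

\bibitem{XG18} L. Xin and D. A. Goldberg. Asymptotic optimality of tailored base-surge policies in dual-sourcing inventory systems. \emph{Management Science}, 64, 2018.

\bibitem{Zip08} P. Zipkin. On the structure of lost-sales inventory models. \emph{Operations Research}, 56, 2008.

\end{thebibliography}

\end{document}
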